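\documentclass[12pt]{article}
\usepackage{mathtools,amsfonts,amssymb,amsthm}
\usepackage[a4paper, margin=2.2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sZ}{{}^*\mathbb{Z}}
\newcommand{\sR}{{}^*\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\st}{st}

\begin{document}

\begin{center}
\LARGE \textbf{Non-coherence of the Group Ring of $SL_3(\Z)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\large \textbf{Abstract}
\end{center}

Serre asked whether $SL_3(\Z)$ is a coherent group. We answer the corresponding question for its group ring: for every non-zero ring $K$, the ring $K[SL_3(\Z)]$ is not coherent. It follows that the integral group ring of $GL_n(\Z)$ is coherent if and only if $n \leq 2$, and that no arithmetic subgroup of an almost $\Q$-simple group of $\Q$-rank at least two has a coherent integral group ring. The proof uses a configuration of points and lines to build a finite matrix over the group ring whose kernel is free of infinite rank.

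\section*{Introduction}

A group is coherent if its finitely-generated subgroups are finitely-presented. A ring is right coherent if the same holds for its finitely-generated right ideals, or equivalently, if the solutions of any finite system of homogeneous linear equations form a finitely-generated module. Coherence of $G$ and coherence of $\Z[G]$ each imply that $G$ is homologically coherent, that is, its finitely-generated subgroups are of type $FP_2$. The two properties are therefore often studied together. They are equivalent for finitely-generated soluble groups by Bieri and Strebel \cite{BS79}, and for finitely-generated elementary amenable groups by Hughes, Kielak, Kropholler and Leary \cite{HKKL23}. Jaikin-Zapirain and Linton \cite{JZL23} proved that one-relator groups are coherent, and so are their group algebras in characteristic zero.

For $SL_n(\Z)$ with $n \neq 3$, both questions have well-known answers. The group $SL_2(\Z)$ is virtually free, so it is coherent and has a coherent integral group ring. If $n \geq 4$ then $SL_n(\Z)$ contains a product $F_2 \times F_2$ of free groups, and both properties fail. The coherence of $SL_3(\Z)$ is an open problem of Serre, see \cite{Wis20} and Question 1.3 of \cite{Dur11}. To our knowledge, the coherence of its group ring has also been open, over $\Z$ and over every field. The closest result is due to Ye and Zhang \cite{YZ26}, who found two finitely-generated subgroups of $SL_3(\Z)$ whose intersection is not finitely-generated. Their subgroups lie in $\Z^2 \rtimes SL_2(\Z)$, which has a coherent integral group ring by the amalgamation theorem of \AA berg \cite{Abe82}.

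In this article we settle the ring-theoretic question. We show that the group ring of $SL_3(\Z)$ is not coherent, whatever the coefficients, Theorem \ref{main thm}. This completes the answer for general linear groups, Corollary \ref{GLn cor}, and gives the answer for arithmetic groups of higher $\Q$-rank, Corollary \ref{arithmetic cor}. We do not produce a subgroup of $SL_3(\Z)$ that fails to be finitely-presented, and Serre's question for the group itself remains open. Our theorem does rule out proving homological coherence of $SL_3(\Z)$ by way of coherence of its group ring.

The proof starts from identities of the form $g_1^n g_2^n \cdots g_r^n = 1$ which hold in $SL_3(\Z)$ for all $n$. These have the shape of the relations given by Dicks and Leary \cite{DL99} for the groups of Bestvina and Brady \cite{BB97}. The difficulty is that the $g_i$ might satisfy other relations, which we cannot control. In a module, however, many such identities can be tied together at each generator. With enough of them, an unexpected relation cannot be completed to a solution of the whole system, and we are able to find all the solutions. The final step is a reduction in the manner of Dehn's algorithm, or of the decoding of expander codes by Sipser and Spielman \cite{SS96}.

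\section{Main results}

Rings are associative with identity, and modules are right modules. We write $K[G]$ for the group ring of $G$ over $K$. Throughout, $\Gamma = SL_3(\Z)$.

\begin{thm} \label{main thm}
Let $K$ be a non-zero ring. Then $K[SL_3(\Z)]$ is neither left nor right coherent.
\end{thm}

When $K$ is commutative, $K[G]$ is isomorphic to its opposite ring, and we omit the words ``left'' and ``right''.

\begin{cor} \label{GLn cor}
Let $K$ be a non-zero commutative Noetherian ring, and let $G$ be $SL_n(\Z)$ or $GL_n(\Z)$. Then $K[G]$ is coherent if and only if $n \leq 2$.
\end{cor}

\begin{cor} \label{arithmetic cor}
Let $K$ be a non-zero commutative ring. Let $\Lambda$ be an arithmetic subgroup of a connected almost $\Q$-simple algebraic group of $\Q$-rank at least $2$. Then $K[\Lambda]$ is not coherent.
\end{cor}

Theorem \ref{main thm} comes from the following more precise statement.

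\begin{thm} \label{kernel thm}
There is a finite matrix over $\Z[\Gamma]$ such that, for every non-zero ring $K$, the homomorphism $\Phi: K[\Gamma]^\alpha \rightarrow K[\Gamma]^\delta$ that it defines has a kernel which is free of countably infinite rank.
\end{thm}

In particular, the failure of coherence can be seen in group homology.

\begin{cor} \label{homology cor}
Let $K$ be a field. There is a finitely-presented $K[\Gamma]$-module $Q$ such that $H_2(\Gamma, Q)$ is infinite-dimensional.
\end{cor}

We construct $\Phi$ in Section \ref{system section}, and finish the proof of Theorem \ref{kernel thm} in Section \ref{supports section}. The other results are deduced in Section \ref{arithmetic section}.

\section{Coherent group rings}

We use the following description of coherence, which is contained in Theorem 2.1 of \cite{Cha60}.

\begin{lem} \label{Chase lemma}
A ring $R$ is right coherent if and only if every homomorphism between free right $R$-modules of finite rank has a finitely-generated kernel.
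\end{lem}

The next lemma is also standard.

\begin{lem} \label{subgroup lemma}
Let $H \leq G$ be groups. If $K[G]$ is right coherent, then so is $K[H]$. The converse holds when $H$ has finite index.
\end{lem}
\begin{proof}
As a left $K[H]$-module, $K[G]$ is free, so the functor $- \otimes_{K[H]} K[G]$ is faithfully exact. Let $P$ be the kernel of a homomorphism between free $K[H]$-modules of finite rank. If $K[G]$ is right coherent then $P \otimes_{K[H]} K[G]$ is finitely-generated, so equals $P_0 \otimes_{K[H]} K[G]$ for some finitely-generated $P_0 \leq P$. Hence $P = P_0$.

If $H$ has finite index, a free $K[G]$-module of finite rank is also free of finite rank over $K[H]$. The converse then follows from Lemma \ref{Chase lemma}.
\end{proof}

\section{A linear system over the group ring} \label{system section}

\subsection{Points and lines}

A \emph{point} is an element $(i,j) \in \Z^2$. A \emph{line} is a set $\{(i,j) \in \Z^2 \mid j = bi + r\}$ with $b, r \in \Z$, and $b$ is its slope. A \emph{flag} is a point together with a line containing it. We write it as $(i,j,b)$.

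For a finite set $Z$ of points and lines, let $I(Z)$ be the number of flags with both members in $Z$. For disjoint sets $Z, Z'$, let $I(Z,Z')$ be the number of flags with one member in each. Logarithms are to base $2$.

\begin{lem} \label{configuration lemma}
There are a set $\cC$ of points and lines, of finite size $N \geq 2$, and a real number $D \geq 100$, with the following properties.
\begin{enumerate}
\item $I(\cC) = DN \log N$.
\item $I(Z) \leq D|Z| \log N$ for every $Z \subseteq \cC$.
\item $I(Z, \cC \setminus Z) \geq D|Z|$ for every $Z \subseteq \cC$ with $|Z| \leq N/2$.
\end{enumerate}
\end{lem}

We take a grid with many incidences, as in \cite{Ele02}, and pass to a densest part of it. This way of finding an expander is familiar from the work of Koml\'os and Szemer\'edi \cite{KS96}.

\begin{proof}
Let $\cC_0$ consist of the points with $1 \leq i \leq L$, $1 \leq j \leq 2L^2$, and the lines with $1 \leq b \leq L$, $1 \leq r \leq L^2$. Then $|\cC_0| = 3L^3$ and $I(\cC_0) = L^4$. Fix $L$ large enough that $I(\cC_0) \geq 100 |\cC_0| \log |\cC_0|$.

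Among the subsets $Z \subseteq \cC_0$ with at least two elements, let $\cC$ maximise $I(Z)/(|Z| \log |Z|)$, and let $D$ be the maximum. Then $I(Z) \leq D|Z| \log |Z|$ for every non-empty $Z \subseteq \cC$, with equality for $Z = \cC$. This gives the first two properties. If $1 \leq |Z| \leq N/2$ and $Z' = \cC \setminus Z$, then
\[ I(Z,Z') = I(\cC) - I(Z) - I(Z') \geq D|Z| \log \frac{N}{|Z|} + D|Z'| \log \frac{N}{|Z'|} \geq D|Z|. \qedhere \]
\end{proof}

Fix $\cC$, $N$ and $D$ for the rest of the article, and let $\Theta$ be the set of flags with both members in $\cC$. By the third property, each point and each line of $\cC$ belongs to at least $100$ flags of $\Theta$.

\subsection{Identities in $SL_3(\Z)$}

Write the vectors of $\R^3$ as $(w,c)$ with $w \in \R^2$ and $c \in \R$. For $d, w \in \R^2$, let $[d,w] = \det(d,w)$. For $d \in \Z^2$, define $X(d), Y(d) \in \Gamma$ by
\[ X(d)(w,c) = (w + cd, \; c), \qquad Y(d)(w,c) = (w, \; c + [d,w]). \]
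Both $X$ and $Y$ are homomorphisms from $\Z^2$ to $\Gamma$. For a flag $h = (i,j,b)$, define
\begin{equation} \label{rho eq}
\rho_d(h)(w,c) = \big( w + (ic + j[d,w])d, \;\; c + b[d,w] \big).
\end{equation}
This is a unipotent integer matrix, so it belongs to $\Gamma$. Since $[d,d] = 0$, for all $\kappa \in \Z$ we have
\begin{equation} \label{Heisenberg eq}
X(\kappa d)\rho_d(i,j,b) = \rho_d(i + \kappa, j + \kappa b, b), \qquad Y(\kappa d) \rho_d(i,j,b) = \rho_d(i,j,b+\kappa).
\end{equation}
Thus $X(d)$ moves the point of a flag along its line, and $Y(d)$ turns the line about its point.

Let $M$ be a positive integer, which will be taken large. Put
\[ A = \begin{pmatrix} 2 & 1 \\ 1 & 1 \end{pmatrix}^M, \qquad v = \begin{pmatrix} 1 \\ 0 \end{pmatrix}, \qquad d_n = A^{-n}v - v \quad (n \in \Z). \]
We regard $A$ as an element of $\Gamma$ by $A(w,c) = (Aw, c)$. For $\kappa \in \Z$, define two conjugates of $A$,
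\[ x_\kappa = X(\kappa v) A X(-\kappa v), \qquad y_\kappa = Y(\kappa v) A Y(-\kappa v). \]
These have infinite order. We have $A^{-1}X(d)A = X(A^{-1}d)$, and likewise for $Y$, so
\begin{equation} \label{powers eq}
x_\kappa^n = A^n X(\kappa d_n), \qquad y_\kappa^n = A^n Y(\kappa d_n) \qquad (n \in \Z).
\end{equation}

\begin{defn}
We define a finite directed graph with vertex set $V = \Theta \times \{0,1\}$. Each edge $e$ has an initial vertex $e^-$, a terminal vertex $e^+$, a non-zero \emph{parameter} $\kappa \in \Z$, and a label $g_e \in \Gamma$. Let $h = (i,j,b)$ and $h'$ be distinct flags of $\Theta$.
\begin{itemize}
\item If $h' = (i + \kappa, j + \kappa b, b)$, there is an \emph{$x$-edge} from $(h,0)$ to $(h',1)$, with parameter $\kappa$ and label $x_\kappa$.
\item If $h' = (i,j,b+\kappa)$, there is a \emph{$y$-edge} from $(h,0)$ to $(h',1)$, with parameter $\kappa$ and label $y_\kappa$.
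\end{itemize}
The set of all these edges is $E$.
\end{defn}

Each vertex lies on at least $99$ edges of each kind, and distinct $x$-edges at a vertex have distinct parameters. Only the labels depend on $M$.

For $n \in \Z$, define $\gamma_n : V \rightarrow \Gamma$ by
\[ \gamma_n(h,0) = \rho_{d_n}(h), \qquad \gamma_n(h,1) = A^n \rho_{d_n}(h). \]
By \eqref{Heisenberg eq} and \eqref{powers eq},
\begin{equation} \label{edge eq}
\gamma_n(e^+) = g_e^n \, \gamma_n(e^-) \qquad \text{for all } e \in E, \; n \in \Z.
\end{equation}
So every cycle in the graph gives an identity of the kind described in the introduction.

\subsection{The system and its solutions}

Let $K$ be a non-zero ring. Define
\[ \Phi: K[\Gamma]^V \oplus K[\Gamma]^E \rightarrow K[\Gamma]^E, \qquad \Phi(f,f')_e = f_{e^+} - g_e f_{e^-} - (g_e^2 - 1) f'_e. \]
Left multiplication by $g_e^2 - 1$ is injective, because $g_e$ has infinite order. So the kernel of $\Phi$ is isomorphic to
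\[ P = \{ f \in K[\Gamma]^V \mid f_{e^+} - g_e f_{e^-} \in (g_e^2-1)K[\Gamma] \text{ for all } e \in E \}. \]
By \eqref{edge eq}, the element $\theta_n = (\gamma_n(u))_{u \in V}$ lies in $P$ whenever $n$ is odd. We will show that these elements form a basis. First we restate the equations defining $P$.

\begin{defn}
A \emph{site} is a pair $s = (u,g) \in V \times \Gamma$. Let $e$ be an edge joining $u$ to $u'$, in either direction. The \emph{track} of $e$ through $s$ consists of the sites
\[ (u, g_e^m g) \text{ for } m \text{ even}, \qquad (u', g_e^m g) \text{ for } m \text{ odd}. \]
We call $m$ the \emph{offset} of such a site from $s$. A track is an $x$-track or a $y$-track according to the kind of $e$, and it has the same parameter as $e$.
\end{defn}

We regard $f \in K[\Gamma]^V$ as a finitely-supported function on sites, where $f(u,g)$ is the coefficient of $g$ in $f_u$. An element of $K[\Gamma]$ lies in $(g_e^2-1)K[\Gamma]$ exactly when its coefficients sum to zero on each coset $\langle g_e^2 \rangle g$. Therefore $f \in P$ if and only if
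\begin{equation} \label{track eq}
\sum_{m \text{ even}} f(e^-, g_e^m g) = \sum_{m \text{ odd}} f(e^+, g_e^m g) \qquad \text{for all } e \in E, \; g \in \Gamma.
\end{equation}
This is one equation for each track.

\begin{prop} \label{independence prop}
For all sufficiently large $M$, and every non-zero ring $K$, the elements $\theta_n$ with $n$ odd are linearly independent over $K[\Gamma]$.
\end{prop}

\begin{prop} \label{majority prop}
For all sufficiently large $M$, and every non-zero ring $K$, the following holds. If $f \in P$ is non-zero, there are an odd integer $n$, an element $g \in \Gamma$, and a non-zero $\lambda \in K$, such that
\[ f(u, \gamma_n(u)g) = \lambda \]
for more than half of the vertices $u \in V$.
\end{prop}

These two propositions give the theorem.

\begin{proof}[Proof of Theorem \ref{kernel thm}]
Fix $M$ for which both propositions hold. Let $f \in P$ be non-zero, and take $n, g, \lambda$ as in Proposition \ref{majority prop}. The support of $\theta_n g \lambda$ has $|V|$ sites, and $f$ agrees with $\theta_n g \lambda$ on more than half of them. So $f - \theta_n g \lambda \in P$ has smaller support than $f$. By induction, the $\theta_n$ with $n$ odd generate $P$. By Proposition \ref{independence prop}, they form a basis of $P \cong \ker \Phi$.
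\end{proof}

\section{Supports of solutions} \label{supports section}

In this section we prove Propositions \ref{independence prop} and \ref{majority prop}.

\subsection{Overview of the proof}

\begin{defn}
A set of sites is \emph{closed} if it is finite and non-empty, and no track meets it in exactly one site.
\end{defn}

By \eqref{track eq}, the support of a non-zero element of $P$ is closed. A union of finitely many closed sets is also closed. We study a closed set $S$ as follows.

\begin{itemize}
\item We apply the group element of each site to a fixed vector, obtaining a vector $(w,c)$. We look at the sites of $S$ where $|c|$ is comparable to its maximum.
\item Moving along a $y$-track by an offset $m$ greatly increases $|c|$, unless $w/c$ lies in a thin strip $T_m$. So at each of these sites, $w/c$ lies in one of the strips.
\item There is one expected way for a move along an $x$-track to lead from a strip to a strip. Other ways may occur, but from a given site they occur for at most $8$ parameters.
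\item Starting where $|c|$ is largest, the expected moves force $S$ to contain more and more of the support of one element $\theta_n g$. The expansion of $\cC$ shows that this continues until more than half of that support is reached.
\end{itemize}

\subsection{Passing to an ultrapower} \label{ultrapower subsection}

To avoid keeping track of constants, we let $M$ be infinitely large. See \cite{Gol98} for the language used here.

Suppose that one of the two propositions fails for infinitely many $M$. For each such $M$, choose a coefficient ring and a counterexample. Fix a non-principal ultrafilter on this set of integers, and take ultraproducts. We obtain the ordered field $\sR$, the ring $\sZ$, and the group ${}^*\Gamma = SL_3(\sZ)$. The graph $(V,E)$ and its parameters are unchanged, since they do not depend on $M$.

For the rest of this section, sites belong to $V \times {}^*\Gamma$, and offsets and exponents belong to $\sZ$. A closed set means an ultraproduct of closed sets. By \L o\'s's theorem, the identities of Section \ref{system section} remain true, and the maxima that we take over closed sets exist. It is enough to contradict the ultraproduct of the counterexamples.

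An element of $\sR$ or $\sR^2$ is \emph{bounded} if its norm is less than some real number. It is \emph{infinitesimal} if its norm is less than every positive real number. A bounded $t \in \sR$ differs by an infinitesimal from a unique real number $\st(t)$, its standard part. Parameters of edges are ordinary non-zero integers, so they are bounded and not infinitesimal.

The eigenvalues of $A$ are $\tau$ and $\tau^{-1}$, where $\tau = \big(\tfrac{3+\sqrt{5}}{2}\big)^M$ is now unbounded. This has two consequences that we will use repeatedly.
\begin{itemize}
\item If $p > q$, then $\tau^p - \tau^q = \tau^p(1 + \eta)$ with $\eta$ infinitesimal.
\item For $t \in \sR$, there is at most one $p \in \sZ$ such that $\tau^p t$ is bounded and not infinitesimal.
\end{itemize}

\subsection{The strips}

Write $v = v_1 + v_2$, where $Av_1 = \tau v_1$ and $Av_2 = \tau^{-1}v_2$. The vectors $v_1, v_2$ form a basis of $\R^2$ which does not depend on $M$, so $\Delta = [v_1, v_2]$ is a non-zero real number. For $z \in \sR^2$, write $z = z_1v_1 + z_2v_2$. We have $d_m = (\tau^{-m}-1)v_1 + (\tau^m - 1)v_2$, which is unbounded if $m \neq 0$. Direct calculation gives
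\begin{align}
[d_m, z] &= -\Delta (\tau^m - 1)(z_1 + \tau^{-m}z_2), \label{pairing eq} \\
[d_m, d_n] &= \Delta (\tau^m - 1)(\tau^n - 1)(\tau^{-n} - \tau^{-m}). \label{angle eq}
\end{align}
Since $\det A = 1$, we also have
\begin{equation} \label{reverse eq}
A^m d_m = -d_{-m}, \qquad [d_{-m}, A^m(z + \kappa d_m)] = -[d_m, z] \quad \text{for all } \kappa.
\end{equation}

\begin{defn}
For non-zero $m \in \sZ$, let $T_m = \{ z \in \sR^2 \mid [d_m, z] \text{ is bounded} \}$.
\end{defn}

\begin{lem} \label{two strips lemma}
Let $m, n \in \sZ$ be distinct and non-zero. Then $[d_m, d_n]$ is unbounded, and every element of $T_m \cap T_n$ is bounded.
\end{lem}
\begin{proof}
We may assume $m > n$. By \eqref{angle eq}, $[d_m,d_n] = \pm \Delta \tau^k (1+\eta)$ with $\eta$ infinitesimal, where
\[ k = \max(m,0) + \max(n,0) - n \geq \max(|m|, |n|). \]
So $[d_m,d_n]$ is unbounded, and both $d_m/[d_m,d_n]$ and $d_n/[d_m,d_n]$ are bounded. The second claim now follows from the identity $[d_m,d_n]z = [d_m,z]d_n - [d_n,z]d_m$.
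\end{proof}

By \eqref{reverse eq}, the map $z \mapsto A^l(z + \kappa d_l)$ sends $T_l$ to $T_{-l}$. The next lemma says that for most $\kappa$, this is the only way in which it can send a given $z$ into a strip. The bound is uniform in $z$, and covers all exponents at once.

\begin{lem} \label{eight lemma}
For each $z \in \sR^2$, there is a set $B(z)$ of at most $8$ real numbers with the following property. Let $\kappa \in \Z$ be non-zero with $\kappa \notin B(z)$, and let $l, m \in \sZ$ be non-zero. If $A^l(z + \kappa d_l) \in T_m$, then $z \in T_l$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of non-zero standard parts of bounded numbers of the form $\tau^p z_1 + \tau^q z_2$, where $p, q \in \sZ$. We show that $|\Sigma| \leq 4$.

Suppose both summands are bounded. Each summand has at most one possible non-zero standard part, so this case contributes at most three elements of $\Sigma$. Otherwise both summands are unbounded. Their ratio $\tau^{q-p}z_2/z_1$ then has standard part $-1$, and this determines $q-p$. The sum is thus $\tau^p$ times the fixed number $z_1 + \tau^{q-p}z_2$, so this case contributes at most one element.

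Put $B(z) = \Sigma \cup (-\Sigma)$, and suppose that $A^l(z + \kappa d_l) \in T_m$. If $m = -l$, then $z \in T_l$ by \eqref{reverse eq}. Suppose that $m \neq -l$. The number
\[ [d_m, A^l(z + \kappa d_l)] = [d_m, A^l z] - \kappa [d_m, d_{-l}] \]
is bounded, whilst $[d_m, d_{-l}]$ is unbounded by Lemma \ref{two strips lemma}. So $\kappa$ is the standard part of
\[ \frac{[d_m, A^l z]}{[d_m, d_{-l}]} = \frac{\tau^l z_1 + \tau^{-l-m}z_2}{(1 - \tau^{-l})(\tau^l - \tau^{-m})}, \]
where we have used \eqref{pairing eq} and \eqref{angle eq}. Each factor of the last denominator is a difference of two distinct powers of $\tau$. So that denominator is $\pm \tau^k(1+\eta)$, for some $k \in \sZ$ and some infinitesimal $\eta$. Hence $\kappa$ or $-\kappa$ is the standard part of $\tau^{l-k}z_1 + \tau^{-l-m-k}z_2$. Thus $\kappa \in B(z)$, a contradiction.
\end{proof}

\subsection{The summit of a closed set}

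Fix $\omega \in \R^3$ with coordinates linearly independent over $\Q$. For a site $s = (u,g)$, write $g\omega = (w(s), c(s))$. Then $c(s) \neq 0$, and we put $z(s) = w(s)/c(s)$.

Let $s'$ have offset $m$ from $s$, on a track with parameter $\kappa$. By \eqref{powers eq},
\begin{align}
c(s') &= c(s), \quad z(s') = A^m\big(z(s) + \kappa d_m\big) && \text{on an $x$-track}, \label{x move eq} \\
c(s') &= c(s)\big(1 + \kappa [d_m, z(s)]\big) && \text{on a $y$-track}. \label{y move eq}
\end{align}

\begin{defn}
Let $S$ be a closed set. A \emph{summit} of $S$ is a site $s_0 \in S$ at which $|c|$ is largest and, subject to this, the Euclidean norm $\|z\|$ is largest. A site $s \in S$ is \emph{high} if $c(s)/c(s_0)$ is not infinitesimal.
\end{defn}

\begin{lem} \label{high lemma}
Let $s$ be a high site of a closed set $S$.
\begin{enumerate}
\item There is a non-zero $m \in \sZ$ with $z(s) \in T_m$.
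\item Suppose that $z(s) \in T_m$ and $z(s)$ is unbounded. Take any $y$-track through $s$, or any $x$-track through $s$ whose parameter is not in $B(z(s))$. This track meets $S$ in exactly two sites, namely $s$ and the site at offset $m$.
\end{enumerate}
\end{lem}
\begin{proof}
Every track through $s$ contains another site of $S$. Let $s'$ be any such site, at offset $l \neq 0$.

On a $y$-track, $c(s')/c(s)$ is bounded because $s$ is high. So $z(s) \in T_l$ by \eqref{y move eq}. Every vertex lies on a $y$-edge, so this proves the first part.

On an $x$-track with parameter $\kappa$, the site $s'$ is high by \eqref{x move eq}. By the first part applied to $s'$, the vector $A^l(z(s) + \kappa d_l)$ lies in some strip. If $\kappa \notin B(z(s))$, then $z(s) \in T_l$ by Lemma \ref{eight lemma}.

So in both cases of the second part, $z(s) \in T_l \cap T_m$. By Lemma \ref{two strips lemma}, $l = m$.
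\end{proof}

\begin{lem} \label{summit lemma}
Let $s_0$ be a summit of a closed set $S$. Then $z(s_0)$ is unbounded. It lies in $T_m$ for a unique $m$, and this $m$ is odd.
\end{lem}
\begin{proof}
Put $z = z(s_0)$. Let $u_0$ be the vertex of $s_0$, and let $J$ be the set of parameters of the $x$-edges at $u_0$, so $|J| \geq 99$.

Suppose that $z$ is bounded, and choose $\kappa \in J$ different from $\st(z_1)$ and $\st(z_2)$. The corresponding $x$-track contains a site $s' \in S$ at some offset $l \neq 0$. By \eqref{x move eq}, $c(s') = c(s_0)$ and
\[ z(s') = \tau^l(z_1 - \kappa)v_1 + \tau^{-l}(z_2 - \kappa)v_2 + \kappa v. \]
This vector is unbounded, contradicting the choice of $s_0$. So $z$ is unbounded. By Lemmas \ref{high lemma} and \ref{two strips lemma}, it lies in a unique strip $T_m$.

Suppose that $m$ is even. Since $A^m d_m = -d_{-m}$ is unbounded, there is at most one $\kappa \in J$ for which $A^m(z + \kappa d_m)$ is bounded. Remove from $J$ this element, the elements of $B(z)$, and the nine smallest and nine largest elements. Let $\kappa$ be one of those remaining.

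By Lemma \ref{high lemma}, the site $s'$ at offset $m$ on the corresponding $x$-track belongs to $S$. Its vertex is again $u_0$, since $m$ is even. It has $c(s') = c(s_0)$, and $z(s') = A^m(z + \kappa d_m)$ is an unbounded element of $T_{-m}$. Let $\kappa' \in J \setminus B(z(s'))$. Applying Lemma \ref{high lemma} to $s'$, we find a site $s'' \in S$ with $c(s'') = c(s_0)$ and
\[ z(s'') = A^{-m}\big(z(s') + \kappa' d_{-m}\big) = z + (\kappa - \kappa')d_m. \]
As $|B(z(s'))| \leq 8$, we can take $\kappa' < \kappa$, and we can also take $\kappa' > \kappa$. So $\|z + td_m\| \leq \|z\|$ for some positive $t$ and for some negative $t$. This is impossible, because $\|z + td_m\|^2$ is a strictly convex function of $t$. Therefore $m$ is odd.
\end{proof}

We can now prove the first of the two propositions.

\begin{proof}[Proof of Proposition \ref{independence prop}]
A counterexample is a relation $\sum_k \theta_{n_k} g_k \lambda_k = 0$ over a non-empty finite index set, where the $n_k$ are odd, the pairs $(n_k, g_k) \in \Z \times \Gamma$ are distinct, and the $\lambda_k \in K$ are non-zero. The union $S$ of the supports of the $\theta_{n_k}g_k$ is closed. Pass to the ultraproduct, and let $s_0$ be a summit of $S$.

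The sum vanishes at $s_0$, so $s_0$ lies in the supports of two of its terms, with indices $k \neq k'$. If $n_k = n_{k'}$ then $g_k = g_{k'}$, so we must have $n_k \neq n_{k'}$. By \eqref{edge eq}, a $y$-track through $s_0$ contains sites of $S$ at offsets $n_k$ and $n_{k'}$, or else at offsets $-n_k$ and $-n_{k'}$. So it meets $S$ in at least three sites. This contradicts Lemmas \ref{high lemma} and \ref{summit lemma}.
\end{proof}

\subsection{Proof of Proposition \ref{majority prop}}

Let $f$ be an ultraproduct of counterexamples, as in subsection \ref{ultrapower subsection}, and let $S$ be its support. Let $s_0 = (u_0, g_0)$ be a summit of $S$, and put $\lambda = f(s_0)$. Rescaling $\omega$ changes none of the vectors $z(s)$, so we may assume that $c(s_0) = 1$.

Write $u_0 = (h_0, \epsilon_0)$, and let $m$ be given by Lemma \ref{summit lemma}. Put $n = m$ if $\epsilon_0 = 0$, and $n = -m$ if $\epsilon_0 = 1$. Then $n$ is odd. Define
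\[ g = \gamma_n(u_0)^{-1}g_0, \qquad s_u = (u, \gamma_n(u)g) \quad (u \in V), \]
so that $s_{u_0} = s_0$. Call a vertex $u$ \emph{marked} if $f(s_u) = \lambda$. We will show that more than half of the vertices are marked. Since $V$ is an ordinary finite set, this contradicts the choice of $f$, by \L o\'s's theorem.

Write $g\omega = (w,c)$ and $\beta = [d_n, w]$. For a flag $h = (i,j,b) \in \Theta$, put
\[ w_h = w + (ic + j\beta)d_n, \qquad c_h = c + b\beta. \]
By \eqref{rho eq}, the sites $s_{(h,0)}$ and $s_{(h,1)}$ have vectors $(w_h, c_h)$ and $(A^n w_h, c_h)$. Notice that $w_h$ depends only on the point of $h$, and $c_h$ depends only on its line. By \eqref{reverse eq},
\begin{equation} \label{beta eq}
[d_n, w_h] = \beta, \qquad [d_{-n}, A^n w_h] = -\beta.
\end{equation}
We have $c_{h_0} = 1$ and $z(s_0) \in T_m$. So $\beta$ is bounded, and hence every $c_h$ is bounded.

\begin{defn}
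The line of $h$ is \emph{low} if $c_h$ is infinitesimal. The point of $h$ is \emph{exceptional} if $w_h$ or $A^n w_h$ is bounded. The flag $h$ is \emph{regular} if its line is not low and its point is not exceptional.
\end{defn}

\begin{lem} \label{regular lemma}
Each point of $\cC$ lies on at most one low line. A line of $\cC$ which is not low contains at most two exceptional points.
\end{lem}
\begin{proof}
Suppose two low lines have different slopes. Then $\beta$ is infinitesimal, so every $c_h$ is infinitesimal. This contradicts $c_{h_0} = 1$, and the first statement follows.

Let $h = (i,j,b)$ and $h' = (i + \kappa, j + \kappa b, b)$ be distinct flags on a line which is not low. Then
\[ w_{h'} - w_h = \kappa c_h d_n, \qquad A^n w_{h'} - A^n w_h = -\kappa c_h d_{-n} \]
are both unbounded. So on this line, $w_h$ is bounded for at most one point, and $A^n w_h$ is bounded for at most one point.
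\end{proof}

Call a vertex \emph{live} if it is marked, and it either equals $u_0$ or has a regular flag.

\begin{lem} \label{spreading lemma}
Let $u$ be a live vertex. Every vertex joined to $u$ by a $y$-edge is marked. All but at most $8$ of the vertices joined to $u$ by an $x$-edge are marked.
\end{lem}
\begin{proof}
Write $u = (h, \epsilon)$, and put $n' = (-1)^\epsilon n$. The site $s_u$ lies in $S$, since $\lambda \neq 0$. It is high, and $z(s_u)$ is an unbounded element of $T_{n'}$. For $u = u_0$ this is Lemma \ref{summit lemma}, and otherwise it follows from regularity and \eqref{beta eq}.

Let $e$ join $u$ to $u'$, and suppose that $e$ is a $y$-edge, or an $x$-edge with parameter outside $B(z(s_u))$. By Lemma \ref{high lemma}, the track of $e$ through $s_u$ meets $S$ only in $s_u$ and the site at offset $n'$. By \eqref{edge eq}, that site is $s_{u'}$. Since $n'$ is odd, equation \eqref{track eq} for this track reads $f(s_{u'}) = f(s_u)$.
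\end{proof}

It remains to count. Call a flag $h$ \emph{full} if it is regular and both $(h,0)$ and $(h,1)$ are marked. Call a line \emph{active} if it is the line of the flag of some live vertex. Let $Z \subseteq \cC$ consist of the active lines and the points of the full flags. Then $Z$ is non-empty, since $u_0$ is live, and both members of a full flag lie in $Z$.

\begin{lem} \label{counting lemma}
At most $20|Z|$ flags of $\Theta$ have a member in $Z$ and are not full.
\end{lem}
\begin{proof}
Let $\ell$ be an active line, and let $(h, \epsilon)$ be a live vertex with $h$ on $\ell$. The line $\ell$ is not low, so at most two of its flags are not regular, by Lemma \ref{regular lemma}. By Lemma \ref{spreading lemma}, the vertex $(h', 1-\epsilon)$ is marked for all but at most $9$ flags $h'$ on $\ell$, counting $h$ among the exceptions. As $\ell$ has at least $100$ flags, one of these vertices is live. Applying Lemma \ref{spreading lemma} to it, we see that $(h', \epsilon)$ is also marked for all but at most $9$ flags $h'$ on $\ell$. So at most $2 + 9 + 9 = 20$ flags on $\ell$ are not full.

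Now let $h$ be a full flag, and let $h'$ be another flag with the same point. By Lemma \ref{spreading lemma}, both $(h',0)$ and $(h',1)$ are marked. The common point is not exceptional, so $h'$ is full unless its line is low. By Lemma \ref{regular lemma}, at most one flag at each point of $Z$ is not full.
\end{proof}

\begin{proof}[Proof of Proposition \ref{majority prop}]
Let $Z' = \cC \setminus Z$. No flag with a member in $Z'$ is full, so $I(Z,Z') \leq 20|Z|$ by Lemma \ref{counting lemma}. As $D \geq 100$ and $Z$ is non-empty, the third part of Lemma \ref{configuration lemma} shows that $|Z| > N/2$. We may therefore apply it to $Z'$, obtaining
\[ D|Z'| \leq I(Z,Z') \leq 20N. \]
By the second part of that lemma, $I(Z') \leq D|Z'| \log N \leq 20N \log N$. So the number of flags of $\Theta$ which are not full is at most
\[ 20|Z| + I(Z') \leq 40 N \log N = \frac{40}{D}|\Theta| < \frac{1}{2}|\Theta|. \]
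More than half of the flags are full, and hence more than half of the vertices are marked. This is the required contradiction.
\end{proof}

The proof of Theorem \ref{kernel thm} is now complete.

\section{Coherence for arithmetic groups} \label{arithmetic section}

\subsection{The group ring of $SL_3(\Z)$}

\begin{proof}[Proof of Theorem \ref{main thm}]
Over a non-zero ring, a free module of infinite rank is not finitely-generated. So $K[\Gamma]$ is not right coherent, by Theorem \ref{kernel thm} and Lemma \ref{Chase lemma}. Inversion in $\Gamma$ gives an isomorphism $K[\Gamma]^{op} \cong K^{op}[\Gamma]$. Applying the result to $K^{op}$ shows that $K[\Gamma]$ is not left coherent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{homology cor}]
Let $Q$ be the cokernel of $\Phi$. By Theorem \ref{kernel thm}, it has a free resolution
\[ 0 \rightarrow \bigoplus_{n \text{ odd}} K[\Gamma] \rightarrow K[\Gamma]^\alpha \rightarrow K[\Gamma]^\delta \rightarrow Q \rightarrow 0. \]
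So $H_2(\Gamma, Q) = \mathrm{Tor}_2^{K[\Gamma]}(Q,K)$ is the kernel of a linear map from an infinite-dimensional vector space to $K^\alpha$.
\end{proof}

\subsection{General linear groups and groups of higher $\Q$-rank}

\begin{proof}[Proof of Corollary \ref{GLn cor}]
If $n \geq 3$ then $G$ contains $\Gamma$, so $K[G]$ is not coherent by Theorem \ref{main thm} and Lemma \ref{subgroup lemma}. If $n \leq 2$, then $G$ has a finitely-generated free subgroup of finite index. The group ring of a finitely-generated free group over a commutative Noetherian ring is coherent, see \cite{Abe82} and subsection 1.2 of \cite{JZL23}. So $K[G]$ is coherent by Lemma \ref{subgroup lemma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{arithmetic cor}]
A connected almost $\Q$-simple group of $\Q$-rank at least $2$ receives a $\Q$-homomorphism with finite kernel from $SL_3$ or from $Sp_4$, by Proposition I.1.6.2 of \cite{Mar91}. A sufficiently small torsion-free subgroup of finite index in $SL_3(\Z)$ or $Sp_4(\Z)$ therefore embeds in $\Lambda$. By Lemma \ref{subgroup lemma}, it is enough to treat these two groups.

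The first is covered by Theorem \ref{main thm}. The second contains $SL_2(\Z) \times SL_2(\Z)$, and hence $F_2 \times F_2$. Let $H$ be the kernel of the homomorphism $F_2 \times F_2 \rightarrow \Z$ sending the four standard generators to $1$. By the Main Theorem of \cite{BB97}, applied to a cycle of length four, $H$ is finitely-generated but not of type $FP_2$ over $K$. So the augmentation ideal of $K[H]$ is finitely-generated and not finitely-presented. By Lemma \ref{subgroup lemma}, $K[Sp_4(\Z)]$ is not coherent.
\end{proof}

\begin{thebibliography}{HKKL23}

\bibitem[\AA be82]{Abe82}
Hans \AA berg, \emph{Coherence of amalgamations}, Journal of Algebra, volume 78, pp. 372--385 (1982).

\bibitem[BB97]{BB97}
Mladen Bestvina, Noel Brady, \emph{Morse theory and finiteness properties of groups}, Inventiones Mathematicae, volume 129, pp. 445--470 (1997).

\bibitem[BS79]{BS79}
Robert Bieri, Ralph Strebel, \emph{Soluble groups with coherent group rings}, in \emph{Homological Group Theory}, London Mathematical Society Lecture Note Series 36, Cambridge University Press, pp. 235--240 (1979).

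\bibitem[Cha60]{Cha60}
Stephen U. Chase, \emph{Direct products of modules}, Transactions of the American Mathematical Society, volume 97, pp. 457--473 (1960).

\bibitem[DL99]{DL99}
Warren Dicks, Ian J. Leary, \emph{Presentations for subgroups of Artin groups}, Proceedings of the American Mathematical Society, volume 127, pp. 343--348 (1999).

\bibitem[Dur11]{Dur11}
\emph{Questions from the problem session}, LMS--EPSRC Durham Symposium ``Geometry and Arithmetic of Lattices'', notes by S. A. Thomson and J. Thompson, \url{https://maths.durham.ac.uk/lms/093/talks/problems.pdf} (2011).

\bibitem[Ele02]{Ele02}
Gy\"orgy Elekes, \emph{Sums versus products in number theory, algebra and Erd\H{o}s geometry}, in \emph{Paul Erd\H{o}s and his Mathematics II}, Bolyai Society Mathematical Studies 11, pp. 241--290 (2002).

\bibitem[Gol98]{Gol98}
Robert Goldblatt, \emph{Lectures on the Hyperreals}, Graduate Texts in Mathematics 188, Springer (1998).

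\bibitem[HKKL23]{HKKL23}
Sam Hughes, Dawid Kielak, Peter H. Kropholler, Ian J. Leary, \emph{Coherence for elementary amenable groups}, arXiv:2302.03346 (2023).

\bibitem[JZL23]{JZL23}
Andrei Jaikin-Zapirain, Marco Linton, \emph{On the coherence of one-relator groups and their group algebras}, arXiv:2303.05976 (2023).

\bibitem[KS96]{KS96}
J\'anos Koml\'os, Endre Szemer\'edi, \emph{Topological cliques in graphs II}, Combinatorics, Probability and Computing, volume 5, pp. 79--90 (1996).

\bibitem[Mar91]{Mar91}
G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3) 17, Springer (1991).

\bibitem[SS96]{SS96}
Michael Sipser, Daniel A. Spielman, \emph{Expander codes}, IEEE Transactions on Information Theory, volume 42, pp. 1710--1722 (1996).

\bibitem[Wis20]{Wis20}
Daniel T. Wise, \emph{An invitation to coherent groups}, in \emph{What's Next? The Mathematical Legacy of William P. Thurston}, Annals of Mathematics Studies 205, Princeton University Press, pp. 326--414 (2020).

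\bibitem[YZ26]{YZ26}
Shengkui Ye, Qiang Zhang, \emph{$SL(3,\Z)$ is not Howson}, arXiv:2605.25080 (2026).

\end{thebibliography}

\end{document}
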